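\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\title{Near-Critical Mixing within a Phase for the Hard-Core Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hard-core Glauber dynamics on a random $d$-regular bipartite graph, started from a one-sided independent set, at activity $\lambda=\lambda_c(d)\e^{\delta}$. Galanis and \v{S}tefankovi\v{c} proved that for fixed $\delta>0$ the chain mixes within its phase in $n^{3/2+o(1)}$ steps, and left open the case $\delta\to0$. We find the exact asymptotics in this case, for every $d\ge3$. With a constant $c_d>0$ defined on the infinite tree:
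\begin{itemize}
\item If $\delta\sqrt n\to\infty$, the chain mixes within its phase with cutoff at $c_d\,n\log(\delta^2n)/(2\delta)$ steps.
\item If $\delta\sqrt n$ converges, it mixes on the scale $n^{3/2}$ without cutoff, and its distance from equilibrium converges to that of a one-dimensional diffusion.
\item If $\delta\sqrt n\to-\infty$, it mixes with cutoff at $c_d\,n\log(\delta^2n)/|\delta|$ steps.
\end{itemize}
We also give high-accuracy bounds for the phases and an $n^2(\log n)^{O(1)}$-time sampler for the full distribution, uniformly near the threshold. The main ingredient is a log-Sobolev inequality with bounded constant for the model conditioned on a noisy observation of its magnetisation.
\end{abstract}

\section{Introduction}

When a Gibbs distribution has two modes, local Markov chains need a long time to travel between them, yet they may equilibrate quickly inside each one. A standard example is the hard-core model on a random $d$-regular bipartite graph. Above the tree uniqueness threshold $\lambda_c=(d-1)^{d-1}/(d-2)^d$, a typical independent set favours one side of the graph, and worst-case mixing is exponentially slow~\cite{MWW}.

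Galanis and \v{S}tefankovi\v{c}~\cite[Theorem~1]{GS} showed that, for every fixed $\lambda>\lambda_c$, Glauber dynamics started from one side converges to the corresponding phase in $n^{3/2+o(1)}$ steps. They also sampled from the full distribution in time $n^{2+o(1)}$. Their proof uses the fact that two samples from one phase disagree on a subcritical set. This set becomes critical as $\lambda\downarrow\lambda_c$, and they pose the problem of treating activities with $\lambda-\lambda_c=o(1)$.

We solve this problem for every degree and every rate of approach. We determine the mixing time including its leading constant, and follow it through the window in which the two phases merge.

\subsection{Our results}

Fix $d\ge3$, and let $G=(V^+\sqcup V^-,E)$ be a uniformly random $d$-regular bipartite graph with $n$ vertices on each side. The hard-core distribution on the independent sets of $G$ is $\mu(I)\propto\lambda^{|I|}$. We write $\lambda=\lambda_c\e^\delta$. The magnetisation is $M(I)=|I\cap V^+|-|I\cap V^-|$, and the plus phase is $\mu^+=\mu(\,\cdot\mid M\ge0)$. A step of Glauber dynamics resamples a uniformly random vertex given the others. Let $(X_k)$ be this chain with $X_0=V^+$, and put
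\[
t^+(\eps)=\min\{k:\|X_k-\mu^+\|_{\TV}\le\eps\},\qquad t(\eps)=\min\{k:\|X_k-\mu\|_{\TV}\le\eps\}.
\]
The start $V^-$ is treated by symmetry.

Three constants appear in the answer. On the infinite $d$-regular tree, sample $I$ from the unique Gibbs measure at $\lambda_c$, conditioned to contain the root $o$. Run the dynamics from $I$ and from $I\setminus\{o\}$, with the same updates, at rate one per vertex. Let $\mathsf d(s)$ be the expected number of disagreements at time $s$. Set
\[
a=\frac{d(d-2)}{4(d-1)},\qquad b=\frac{d^4(d-2)}{96(d-1)^2},\qquad \kappa(s)=\frac{2\,\mathsf d(s)}{d(1+\lambda_c)},\qquad \kappa=\lim_{s\to\infty}\kappa(s).
\]
We will see that $\kappa$ exists and is positive. For $w\in\mathbb R$, consider the diffusion
\begin{equation}\label{eq:sde}
d\zeta_s=\kappa\,(aw\zeta_s-b\zeta_s^3)\,ds+\sqrt{2\kappa}\,dB_s
\end{equation}
started from its entrance boundary $+\infty$. Let $\Psi_w(s)$ be its total variation distance from stationarity at time $s$. This function is continuous and decreases from $1$ to $0$.

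\begin{theorem}\label{thm:sharp}
Let $d\ge3$, $\eps\in(0,1)$ and $\delta=\delta(n)\to0$. The following hold in probability over $G$.
\begin{enumerate}
\item If $\delta\sqrt n\to\infty$, then $t^+(\eps)=(1+o(1))\dfrac{n\log(\delta^2n)}{2a\kappa\,\delta}$.
\item If $\delta\sqrt n\to w\in\mathbb R$, then $\|X_{\lfloor 2sn^{3/2}\rfloor}-\mu\|_{\TV}\to\Psi_w(s)$ for every $s>0$.
\item If $\delta\sqrt n\to-\infty$, then $t(\eps)=(1+o(1))\dfrac{n\log(\delta^2n)}{a\kappa\,|\delta|}$.
\end{enumerate}
\end{theorem}

Our second result extends both guarantees of \cite[Theorem~1]{GS} to a neighbourhood of the threshold, with constants that do not depend on $\delta$.

\begin{theorem}\label{thm:uniform}
For $d\ge3$ there are $\delta_0,c,C>0$ such that, whp over $G$, the following hold for all $|\delta|\le\delta_0$.
\begin{enumerate}
\item If $\delta\ge Cn^{-1/2}$ and $k\le (n/\delta)\e^{c\delta^2n}$, then
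\[
\|X_k-\mu^+\|_{\TV}\le C\sqrt{\delta^2n}\;\e^{-c\delta k/n}+\e^{-c\delta^2n}.
\]
\item For each fixed $j$, an algorithm outputs an $n^{-j}$-sample from $\mu$ in time $n^2(\log n)^{O(1)}$.
\end{enumerate}
\end{theorem}

Thus $O(n\log n/\delta)$ steps give an $n^{-j}$-sample from $\mu^+$ whenever $C_j\sqrt{\log n/n}\le\delta\le\delta_0$. For fixed $\delta\le\delta_0$, this replaces $n^{3/2+o(1)}$ by $O(n\log n)$. We prove nothing new for $\delta>\delta_0$, and we do not determine the width of the cutoff window.

\subsection{Previous Work}

\noindent\textbf{Sampling within a phase.} The closest work is~\cite{GS}. Convergence from ground states was studied earlier by Gheissari and Sinclair~\cite{GhS} for the Ising model. For large $d$, polynomial-time hard-core samplers on random bipartite graphs were given by Kocurek, Oveis Gharan and Tjowasi~\cite{KOT}, using slices of fixed occupation, and by Narang and Perkins~\cite{NP}, using a quadratic tilt of the magnetisation. Our conditional measures are a variant of the latter. We tilt a sparse random subset of the independent set, which allows every $d\ge3$ near $\lambda_c$.

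\medskip\noindent\textbf{Dynamics near a threshold.} Theorem~\ref{thm:sharp} is modelled on the results of Levin, Luczak and Peres~\cite{LLP} and Ding, Lubetzky and Peres~\cite{DLP1,DLP2} for the Ising model on the complete graph. There the magnetisation is itself a Markov chain, which fails on sparse graphs. For the hard-core model at $\lambda_c$ on graphs of maximum degree $d$, polynomial mixing was proved in~\cite{CCYZ}, and Chen and Jiang~\cite{CJ} obtained $O(n^{4+4/(d-2)})$. Ju, Liu and Yin~\cite{JLY} construct bipartite graphs with near-critical lower bounds on worst-case mixing, in which the scales $n^{3/2}$ and $\delta^2n$ appear. Prodromidis and Sly~\cite{PS} found the limit law of the critical Ising magnetisation on sparse random graphs and deduced a mixing lower bound.

\medskip\noindent\textbf{Techniques.} Random subsets of a configuration underlie the field dynamics~\cite{CFYZ,CE}. The Bochner criterion for a spectral gap that we use comes from~\cite{BCDP,KKO}; see~\cite{CCCYZ,GJM} for independent sets. We upgrade it to an entropy bound using a birth process in the spirit of~\cite{KlL}. Our covariance estimate is a stability version of the contraction argument of~\cite{Weitz,LLY,CLV20}. We also use the two-scale method~\cite{GOVW}, and correctors and Feynman--Kac bounds from the theory of hydrodynamic limits~\cite{KV,KiL}.

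\section{Proof Outline and Organization}

Near $\lambda_c$, the magnetisation is the only slow variable. To make this precise, we observe a noisy version $Y$ of $M$. Given $Y$, the model satisfies a log-Sobolev inequality with bounded constant (Theorem~\ref{thm:lsi}). The density of $Y$ is close to $\e^{-nF(y/n)}$, where $F(x)\approx-a\delta x^2/2+bx^4/4$ (Theorem~\ref{thm:graph}). In Section~\ref{sec:rapid} we combine these facts to obtain entropy decay at a rate of the correct order.

Section~\ref{sec:sharp} identifies the constant. We show that $x=M/n$ follows the equation $\dot x=-\kappa F'(x)$ up to a martingale. Cutoff requires following this equation over an unbounded number of scales, so the errors must be summable. We achieve this with large deviation bounds, and renew a bound on the density of the chain at each scale by hypercontractivity. Theorems~\ref{thm:lsi} and~\ref{thm:graph} are proved in Sections~\ref{sec:lsi} and~\ref{sec:graph}.

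\subsection{Preliminaries}

Positive constants $c,C$ depend only on $d$ unless indicated, and $n$ is large. We assume that the second largest adjacency eigenvalue of $G$ is at most $d-c$, and that $G$ has at most $\sqrt n$ cycles of length at most $\log\log n$. Both hold whp, by~\cite{BDH} and a first moment bound. Uniqueness on the tree at $\lambda_c$~\cite{Kelly} and continuity give:
\begin{itemize}
\item[(U)] For each $\eta>0$ there is $R$ such that, for all activities close enough to $\lambda_c$ and all boundary conditions, the root of the $d$-regular tree of depth $R$ is occupied with probability $1/d\pm\eta$.
\end{itemize}

Let $\xi_v=\pm1$ for $v\in V^\pm$, and $\sigma_v=\mathbf 1\{v\in I\}$. Put $\nabla_vh(I)=h(I)-h(I-v)$ and $\Gamma(g,h)=\sum_{v\in I}\nabla_vg\,\nabla_vh$. Call $h$ \emph{$L$-Lipschitz} if $|\nabla_vh|\le L$ always. We mostly use the continuous-time chain $(I_t)$, which updates each vertex at rate one. It has semigroup $P_t$, generator $\cL$ and Dirichlet form $\cE(g,h)=\mu(\Gamma(g,h))/(1+\lambda)$. We abbreviate $\Gamma(h,h)$ and $\cE(h,h)$ to $\Gamma(h)$ and $\cE(h)$.

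Let $\nu_t$ be the law of $I_t$ when $I_0=V^+$. Write $H(\cdot|\cdot)$ for relative entropy and $\Ent_\pi f=\pi(f\log f)-\pi(f)\log\pi(f)$. If the law of the chain is $f_t\mu$, then $\frac{d}{dt}\Ent_\mu f_t\le-4\cE(\sqrt{f_t})$.

Order independent sets by the coordinates $\xi_v\sigma_v$. The dynamics is monotone and $V^+$ is the top state. Hence the laws of $X_k$ and $I_t$ decrease stochastically in time, dominate $\mu$, and have increasing densities with respect to $\mu$. For $t^\pm=(1\pm\eta)k/(2n)$ and an increasing event $B$, Poisson concentration gives
\begin{equation}\label{eq:sandwich}
\nu_{t^+}(B)-\e^{-c\eta^2k}\le\Pr(X_k\in B)\le\nu_{t^-}(B)+\e^{-c\eta^2k}.
\end{equation}
Let $f$ be the density of $X_k$ and $\pi_+=\mu(M\ge0)$. Applying \eqref{eq:sandwich} to $\{f>1\}$, $\{f>1/\pi_+\}$ and $\{M\ge0\}$, we get
\begin{equation}\label{eq:transfer}
\begin{aligned}
\|X_k-\mu\|_{\TV}&\le\|\nu_{t^-}-\mu\|_{\TV}+\e^{-c\eta^2k},\\
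\|X_k-\mu^+\|_{\TV}&\le\|\nu_{t^-}-\mu^+\|_{\TV}+\nu_{t^+}(M<0)+2\e^{-c\eta^2k}.
\end{aligned}
\end{equation}

The next two lemmas are standard, and are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:conc}
Let $\pi$ be a distribution on the independent sets of an induced subgraph of $G$, with $\Ent_\pi g^2\le C\pi(\Gamma(g))$ for all $g$. Let $\nu$ be another such distribution and $H=H(\nu|\pi)$.
\begin{enumerate}
\item $\sum_v(\nu(\sigma_v)-\pi(\sigma_v))^2\le CH$.
\item If $h$ is $L$-Lipschitz, then $\log\pi(\e^{h-\pi(h)})\le CL^2n$.
\item If $h$ and $\Gamma(h)$ are $L$-Lipschitz and $\pi(\Gamma(h))\le\eta^2n$ with $\eta\le1$, then $|\nu(h)-\pi(h)|\le C\eta\sqrt{nH}+LH/\eta$.
\end{enumerate}
\end{lemma}

For $T\ge1$, let $\mathcal S_T$ consist of the functions $\int P_sM\,\alpha(ds)$, where $\alpha$ is a signed measure on $[0,T]$ of total variation at most $2T$.

\begin{lemma}\label{lem:local}
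\begin{enumerate}
\item For $g,h\in\mathcal S_T$, the functions $h$, $\Gamma(g,h)$ and $\cL h^2-2h\cL h$ are $C_T$-Lipschitz.
\item For each $x>0$ there are $T_0,c_x>0$ such that, if $|\delta|\le c_x$ and $t\ge T_0$, then $\Pr(|M(I_t)|>xn)\le\e^{-c_xn}$ from every initial state.
\item If $\delta\to0$, then $\cE(M,P_sM)/n\to\kappa(s)$ for each $s\ge0$.
\end{enumerate}
\end{lemma}

Since $\cE(M,P_sM)=\cE(P_{s/2}M)$ is nonnegative and nonincreasing in $s$, the limit $\kappa$ exists.

\section{Proof of Rapid Mixing within the Phase}\label{sec:rapid}

Let $K$ and $\theta$ be constants, to be fixed in Theorem~\ref{thm:lsi}. Given $I$, form $S\subseteq I$ by keeping each vertex independently with probability $\theta$. Define
\[
\omega_y(S)=\exp\Big(-\frac{K}{2\theta n}\big[(M(S)-\theta y)^2+(|S|-2\theta n)_+^2\big]\Big),\qquad
w_y(I)=\sqrt{\tfrac{K\theta}{2\pi n}}\;\E[\omega_y(S)\mid I].
\]
Thus $y\mapsto w_y(I)$ is the density of $Y=M(S)/\theta+\mathcal N(0,n/(K\theta))$, except that the observation may be discarded when $|S|>2\theta n$. As $|I|\le n$, for every $I$ we have
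\begin{equation}\label{eq:obs}
\Pr(|S|>2\theta n)\le\e^{-\theta n/3},\qquad \Pr(|Y-M(I)|\ge u)\le2\e^{-cu^2/n}.
\end{equation}
For a finite measure $\nu$ on independent sets, let $\bar\nu(y)=\nu(w_y)$ and $\nu_y=w_y\nu/\bar\nu(y)$. Let $\rho_y$ be the law of $S$ given $Y=y$ when $I\sim\mu$.

\begin{theorem}\label{thm:lsi}
There are $K,\theta>0$ such that, for all $|\delta|\le\theta/4$, $|y|\le n$, $g$ and $\nu$,
\[
\Ent_{\mu_y}g^2\le C\mu_y(\Gamma(g)),\qquad
\Big(\partial_y\log\frac{\bar\nu}{\bar\mu}\Big)^2\le\frac Cn H(\nu_y|\mu_y),\qquad
\Var_{\rho_y}M(S)\le Cn.
\]
\end{theorem}

\begin{theorem}\label{thm:graph}
Let $U=-\log\bar\mu$. There are $x_0,\delta_0>0$ and a function $F(x)=F(\delta,x)$, smooth in both variables and even in $x$, with
\[
F'(x)/x=-a\delta+bx^2+O\big((|\delta|+x^2)^2\big),\qquad F''(x)=-a\delta+3bx^2+O\big((|\delta|+x^2)^2\big),
\]
such that the following holds whp. For all $|\delta|\le\delta_0$ and $|x|\le x_0$, the first two derivatives of $x\mapsto U(nx)-nF(x)$ are at most $\log\log n$ in absolute value.
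\end{theorem}

From now on $G$ satisfies this conclusion. We take $x_0$, and then $\delta_0$, sufficiently small. Let $x_*\ge0$ be the largest zero of $F'$, so that $x_*=0$ for $\delta\le0$ and $x_*^2=(1+O(\delta))a\delta/b$ for $\delta>0$. Put
\[
J=[-x_0n,x_0n],\qquad y_*=nx_*,\qquad\Delta=\max\{|\delta|,n^{-1/2}\},\qquad N=\Delta^2n,\qquad \ell=\sqrt{n/\Delta}.
\]
Call a distribution $\nu$ \emph{central} if $\nu(|M|>x_0n/2)\le\e^{-cn}$. By Lemma~\ref{lem:local}, this holds for $\mu$ and for every distribution $\nu\le2\nu_t$ with $t\ge T_0$. By \eqref{eq:obs}, a central $\nu$ has $\int_J\bar\nu\ge1-\e^{-cn}$.

On $J$ we have $n(F(y/n)-F(x_*))\ge c(|y|-y_*)^2/\ell^2-C$. The same quantity is at most $C(y-y_*)^2/\ell^2$ when $|y-y_*|\le n\sqrt\Delta$. It differs from $U(y)-U(y_*)$ by at most
\[
\frac{|y-y_*|}{n}\log\log n\le C\log(2N)+\frac{\big||y|-y_*\big|}{\ell}.
\]
Since $U$ varies by $O(1)$ within distance $\ell$ of $y_*$, normalisation gives $(2N)^{-C}\le\ell\bar\mu(y_*)\le C$. Using \eqref{eq:obs} for the second line, we obtain
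\begin{equation}\label{eq:static}
\begin{aligned}
\ell\bar\mu(y)&\ge(2N)^{-C}\e^{-C(y-y_*)^2/\ell^2}&&\text{for }|y-y_*|\le n\sqrt\Delta,\\
\mu\big(\big||M|-y_*\big|\ge z\ell\big)&\le(2N)^C\e^{-cz^2}&&\text{for }z\ge0.
\end{aligned}
\end{equation}
For $\delta\ge Cn^{-1/2}$ we have $y_*\asymp\ell\sqrt N$, and hence $\pi_+\ge N^{-C}$.

\subsection{Entropy inequalities}

Let $\nu=f\mu$ be a finite measure and $\cD=\cE(\sqrt f)$. Integrating Theorem~\ref{thm:lsi} over $y$ gives
\begin{equation}\label{eq:twoscale}
\int_J\bar\nu\,H(\nu_y|\mu_y)\,dy\le C\cD,\qquad \int_J\bar\nu\,\Big(\partial_y\log\frac{\bar\nu}{\bar\mu}\Big)^2dy\le\frac{C\cD}{n}.
\end{equation}
Also $\nu_y(\log f)=H(\nu_y|\mu_y)+\log(\bar\nu/\bar\mu)$. If $\nu$ is a central distribution, then $\log f\le Cn$, and therefore
\begin{equation}\label{eq:chain}
H(\nu|\mu)\le C\cD+\int_J\bar\nu\log\frac{\bar\nu}{\bar\mu}+\e^{-cn}.
\end{equation}

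\begin{lemma}\label{lem:entropy}
Let $\nu=f\mu$ be central, $H=H(\nu|\mu)$ and $\cD=\cE(\sqrt f)$.
\begin{enumerate}
\item For every $\tau\in[\Delta,1]$, we have $H\le C\cD/\tau+C\tau^2n$.
\item If $\delta\le0$, then $H\le C\cD/\Delta+\e^{-cn}$.
\item If $\delta\ge Cn^{-1/2}$ and $\nu\le2\nu_t$ for some $t\le\e^{cN}/\delta$, then $\nu(M<0)\le\e^{-cN}$ and $H+\log\pi_+\le C\cD/\Delta+\e^{-cN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\psi=O(n)$ satisfies $(U+\psi)''\ge c\tau/n$ on $J$. By the Bakry--\'Emery criterion~\cite{BGL}, the distribution on $J$ proportional to $\bar\mu\e^{-\psi}$ satisfies a log-Sobolev inequality with constant $Cn/\tau$. With \eqref{eq:twoscale} and \eqref{eq:chain}, this yields
\begin{equation}\label{eq:BE}
H\le\frac C\tau\Big(\cD+n\int_J\bar\nu\,\psi'^2\Big)-\int_J\bar\nu\psi-\log\int_J\bar\mu\e^{-\psi}+\e^{-cn}.
\end{equation}

Theorem~\ref{thm:graph} gives $nU''(y)\ge c(y/n)^2-C\Delta$. Choose a smooth $\chi$, with $\chi'$ compactly supported, such that $cu^2-C+\chi''(u)\ge1$ for all $u$. Then $\psi(y)=\tau^2n\,\chi(y/(n\sqrt\tau))$ is admissible in \eqref{eq:BE}, and Item~1 follows.

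For Item~2, take $\psi=0$ if $\delta\le-n^{-1/2}$. Otherwise the preceding $\psi$ with $\tau=\Delta$ is bounded. The Holley--Stroock perturbation lemma then gives a log-Sobolev inequality for $\bar\mu$ on $J$ with constant $Cn/\Delta$, and we conclude as before.

For Item~3, let $h$ be the function of $M$ that is $0$ below $0.7y_*$, is $1$ above $0.8y_*$, and is linear in between. By \eqref{eq:static}, $\mu(h)\ge N^{-C}$, $\mu(h-h^2)\le\e^{-cN}$ and $\cE(h)\le\delta\e^{-cN}$. Since $P_th$ is largest at $V^+$,
\[
\nu_t(h)\ge\frac{\mu(hP_th)}{\mu(h)}\ge\frac{\mu(h^2)-t\cE(h)}{\mu(h)}\ge1-(1+\delta t)\e^{-cN}.
\]
After decreasing $c$, we get $\nu(M\le0.7y_*)\le\e^{-cN}$ in the stated range of $t$. As $\nu_t$ dominates $\mu$, also $\nu((y_*-M)_+^4)\le Cy_*^4$. Cauchy--Schwarz and \eqref{eq:obs} now give $\int_J\bar\nu\,(\frac23y_*-y)_+^2\le y_*^2\e^{-cN}$.

We have $nU''\ge c\delta$ for $y\ge\frac23y_*$, and $nU''\ge-C\delta$ throughout $J$. So \eqref{eq:BE} applies with $\tau=\delta$ and $\psi=(C\delta/n)(\frac23y_*-y)_+^2$. The term containing $\psi'$ is at most $CN\e^{-cN}$. Finally, $\psi\ge0$ and $\int_J\bar\mu\e^{-\psi}\ge\pi_+-\e^{-cN}$, which proves Item~3.
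\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}, Item 1}

Let $H_t=H(\nu_t|\mu)\le Cn$. Item~1 of Lemma~\ref{lem:entropy} with $\tau=c\sqrt{H_t/n}$ shows that $H_t'\le-cH_t^{3/2}/\sqrt n$ when $t\ge T_0$ and $H_t\ge CN$. Hence
\begin{equation}\label{eq:burn}
H_t\le C(n/t^2+N)\qquad(t>0).
\end{equation}
Let $\delta\ge Cn^{-1/2}$, let $\nu\le2\nu_t$ be a distribution with $t\ge T_0$, and let $t+s\le\e^{cN}/\delta$. Since $\nu P_u\le2\nu_{t+u}$, Item~3 and Gr\"onwall's inequality give
\begin{equation}\label{eq:decay}
H(\nu P_s|\mu)+\log\pi_+\le\e^{-c\Delta s}H(\nu|\mu)+\e^{-cN}.
\end{equation}
If a distribution $\nu'$ has $\nu'(M<0)=q$, the chain rule gives
\[
H(\nu'|\mu)\ge(1-q)\big[H\big(\nu'(\cdot\mid M\ge0)\,\big|\,\mu^+\big)-\log\pi_+\big]+q\log q+(1-q)\log(1-q).
\]
Combining this with \eqref{eq:decay} and Pinsker's inequality,
\begin{equation}\label{eq:tv}
\|\nu P_s-\mu^+\|_{\TV}\le C\e^{-c\Delta s}\sqrt{H(\nu|\mu)}+\e^{-cN}.
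\end{equation}
Take $\nu=\nu_{1/\delta}$, whose entropy is $O(N)$ by \eqref{eq:burn}, and apply \eqref{eq:transfer} with $\eta=1/2$. This proves the claim for $k\ge4n/\delta$, and for smaller $k$ it is trivial.\qed

\medskip
For $\delta\le0$, Item~2 gives \eqref{eq:decay} and \eqref{eq:tv} for all $s$, with $1,\mu,\e^{-cn}$ in place of $\pi_+,\mu^+,\e^{-cN}$. In this case the argument applies from every initial state.

We can now check that $\kappa>0$. At $\delta=0$ the continuous-time mixing time is $O(\sqrt n)$, so the spectral gap is at least $c/\sqrt n$. Also $\Var_\mu M\ge cn^{3/2}$ by \eqref{eq:obs} and \eqref{eq:static}. For fixed $s$ and large $n$, therefore,
\[
\cE(P_{s/2}M)\ge cn^{-1/2}\Var_\mu(P_{s/2}M)\ge cn^{-1/2}\big(\Var_\mu M-s\cE(M)\big)\ge c'n,
\]
where $c'$ does not depend on $s$.

\section{Proof of Cutoff and the Limit Profile}\label{sec:sharp}

Throughout this section $\delta\to0$. We rescale the magnetisation as
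\[
Z(I)=(M(I)-y_*)/\ell,\qquad Z_s=Z(I_{s/\Delta}).
\]
We will compare $M$ with its time average $M_T=\frac1T\int_0^TP_sM\,ds$, where $T$ is a large constant.

\subsection{The drift of the magnetisation}

Let $h$ be $L$-Lipschitz. Applying Theorem~\ref{thm:lsi} to $\nu=(1+\eps h)\mu$ and letting $\eps\to0$ gives $|\partial_y\mu_y(h)|\le CL$. Up to an exponentially small error, $\mu$ is the mixture of the $\mu_y$ with weights $\bar\mu(y)$, and $\int_J|y|\bar\mu=o(n)$. Hence
\begin{equation}\label{eq:lip}
\mu_y(h)=\mu(h)+o(Ln)\qquad\text{when }y=o(n).
\end{equation}

\begin{lemma}\label{lem:drift}
For $h\in\mathcal S_T$ and $y=o(n)$, we have $\mu_y(\cL h)=-U'(y)\big(\cE(M,h)+o(n)\big)+O_T(1)$.
\end{lemma}

\begin{proof}
Dropping the term $(|S|-2\theta n)_+^2$ from $\omega_y$ changes $w_y$ and $\partial_yw_y$ by $O(\e^{-\theta n/3})$. This is negligible because $\bar\mu(y)=\e^{-o(n)}$. Without that term, for $v\in I$,
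\[
w_y(I)=(1-\theta)w_y(I-v)+\theta w_{y-\xi_v/\theta}(I-v).
\]
Let $\phi=\partial_y\log\omega_y=K(M(S)-\theta y)/n$, which is bounded. Taylor's formula gives
\[
\nabla_vw_y(I)=-\xi_v\partial_yw_y(I)+O\big(w_y(I)\,\E[\phi^2+1/n\mid I,Y=y]\big).
\]
Under $\rho_y$, the variable $\phi$ has mean $-U'(y)$ and variance $O(1/n)$. Put $g=\Gamma(M,h)/(1+\lambda)$. Since $\mu(w_y\cL h)=-\cE(w_y,h)$, we obtain
\[
\mu_y(\cL h)=\frac{\partial_y\big(\bar\mu(y)\mu_y(g)\big)}{\bar\mu(y)}+O_T(1+nU'^2)=-U'\mu_y(g)+O_T(1+nU'^2).
\]
The last step uses that $g$ is $C_T$-Lipschitz. The lemma follows from \eqref{eq:lip} and $U'(y)=o(1)$.
\end{proof}

Consider a level $z=z(n)$ in one of two regimes. Either $N\to\infty$ and $\log N\le z\le\sqrt N/\log N$, or $\delta\sqrt n$ converges and $z\ge1$ is fixed. In the second regime constants may depend on $z$. In both,
\begin{equation}\label{eq:scales}
\sqrt n\log n=o(z\ell),\qquad z\ell=O(n\sqrt\Delta).
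\end{equation}
For the first relation, note that either $\Delta\le n^{-1/4}$ or $\log N\ge\frac12\log n$. By \eqref{eq:obs}, given any $I$, we have $|Y-M(I)|=o(z\ell)$ outside an event of superpolynomially small probability. On $J_z=\{|y-y_*|\le4z\ell\}$ we have $|F''(y/n)|\le C\Delta$ and $|U'(y)|\le Cz/\ell$.

Define the rescaled drift and the martingale
\[
\beta(Z)=\frac{\kappa n}{\Delta\ell}F'\Big(x_*+\frac{\ell Z}{n}\Big),\qquad
\cM_s=\frac1\ell\Big(M_T(I_{s/\Delta})-M_T(I_0)-\int_0^{s/\Delta}\cL M_T(I_t)\,dt\Big).
\]
By Lemma~\ref{lem:local}, $\langle\cM\rangle_s\le C_Ts$. We write $\PP_\nu$ for the path measure with initial measure $\nu$.

\begin{lemma}\label{lem:path}
Fix $s,\eps,B>0$. For every sufficiently large $T$ and all large $n$,
\begin{gather}
\PP_\mu\Big(\sup_{u\le s}|Z_u|\le2z,\ \Big|Z_s-Z_0+\int_0^s\beta(Z_u)\,du-\cM_s\Big|>\eps z\Big)\le\e^{-Bz^2},\label{eq:path}\\
\PP_\mu\Big(\sup_{u\le s}|Z_u-Z_0|>\eps z\Big)\le4\e^{-c\eps^2z^2/s}.\label{eq:osc}
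\end{gather}
\end{lemma}

\begin{proof}
By reversibility, the increments of $M$ under $\PP_\mu$ are half the difference of increments of a forward and a backward martingale~\cite{LZ}. Both have jumps of size at most one, occurring at rate at most $2n$. Freedman's inequality gives \eqref{eq:osc}, since $z\ell=o(n/\Delta)$.

Put $R=\cL M_T+\kappa nF'(M/n)$. The expression in \eqref{eq:path} equals
\[
\frac1\ell\Big((M-M_T)(I_{s/\Delta})-(M-M_T)(I_0)+\int_0^{s/\Delta}R(I_t)\,dt\Big).
\]
We have $M_T-M=\cL h$ for $h=\int_0^T(1-u/T)P_uM\,du$. Lemma~\ref{lem:drift} gives $\mu_y(M_T-M)=O_T(\Delta z\ell)$ on $J_z$. Since $\int_{J_z}w_y\,dy\ge1/2$ on $\{|Z|\le2z\}$, Lemma~\ref{lem:conc}(2) yields
\[
\mu\big(|Z|\le2z,\ |M_T-M|>\eps z\ell/3\big)\le4\e^{-c_T\eps^2z^2/\Delta}.
\]
This handles the first two terms.

To treat the integral, fix a small $\eta>0$. We claim that for large $T$, every measure $\nu=g^2\mu$ of mass at most one on $\{|Z|\le3z\}$ satisfies
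\begin{equation}\label{eq:replace}
|\nu(R)|\le\eta\sqrt{n\cE(g)}+\eta z\sqrt{n\Delta}+C_T\cE(g).
\end{equation}
Indeed, $\Delta\ell=n/\ell=\sqrt{n\Delta}$, so the remarks after \eqref{eq:scales} give
\[
\nu(R)=\int_{J_z}\bar\nu(y)\big[\nu_y(\cL M_T)+\kappa nU'(y)\big]dy+o(z\sqrt{n\Delta}).
\]
By Lemma~\ref{lem:local}, $\cE(M,M_T)/n\to\frac1T\int_0^T\kappa(u)\,du$, which is close to $\kappa$ for large $T$. Lemma~\ref{lem:drift} thus gives $|\mu_y(\cL M_T)+\kappa nU'(y)|\le\frac\eta2z\sqrt{n\Delta}$ on $J_z$. Next, $\cL M_T=(P_TM-M)/T$ lies in $\mathcal S_T$, and $\cE(\cL M_T)\le\cE(M)/T^2$ by the spectral theorem. So $\mu_y(\Gamma(\cL M_T))\le Cn/T^2$ by \eqref{eq:lip}, and Lemma~\ref{lem:conc}(3) gives
\[
|\nu_y(\cL M_T)-\mu_y(\cL M_T)|\le\frac CT\sqrt{nH(\nu_y|\mu_y)}+C_TH(\nu_y|\mu_y).
\]
Integrating and using \eqref{eq:twoscale} proves \eqref{eq:replace}.

Let $\chi=\min\{1,(3-|Z|/z)_+\}$ and $\vartheta=\pm z/(\eta\ell)$. Then $\vartheta\to0$ by \eqref{eq:scales}. If $\mu(g^2)=1$, then $\cE(g\chi)\le2\cE(g)+C\Delta$. Applying \eqref{eq:replace} to $g\chi$,
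\[
\vartheta\,\mu(g^2\chi^2R)-\cE(g)\le Cz\sqrt{\Delta\cE(g)}+C\Delta z^2-\tfrac12\cE(g)\le C\Delta z^2.
\]
So the top eigenvalue of $\cL+\vartheta\chi^2R$ is at most $C\Delta z^2$. By the Feynman--Kac formula and Markov's inequality,
\[
\PP_\mu\Big(\Big|\int_0^{s/\Delta}(\chi^2R)(I_t)\,dt\Big|>\frac{\eps z\ell}{3}\Big)\le2\exp\Big(Csz^2-\frac{\eps z^2}{3\eta}\Big).
\]
Taking $\eta$ small proves \eqref{eq:path}.
\end{proof}

\subsection{Passing from one scale to the next}

Suppose that $N\to\infty$ and that $\delta$ has constant sign. Let $\gamma=2a\kappa$ if $\delta>0$ and $\gamma=a\kappa$ if $\delta<0$. By Theorem~\ref{thm:graph}, $\beta(Z)=(\gamma+o(1))Z$ when $Z=o(\sqrt N)$.

\begin{lemma}\label{lem:step}
There is a constant $A_0$ such that the following holds for all fixed $A\ge1$ and $\eps>0$, and all large $n$. Let $\log N\le z\le\sqrt N/\log N$, and let $\nu\le\e^{Az^2}\mu$ be a measure of mass at most one on $\{|Z|\le z\}$. After discarding a set of paths of $\PP_\nu$-mass at most $C_{A,\eps}/z^2$, we have $|Z_1-\e^{-\gamma}Z_0|\le\eps z$, and the law of $I_{1/\Delta}$ is at most $\e^{A_0z^2}\mu$.
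\end{lemma}

The point is that $A_0$ does not depend on $A$.

\begin{proof}
Let $\eps'\ll\min\{\eps,1\}$. Divide $[0,1]$ into a fixed number of intervals of length at most $\eps'$. Make them so short that, by \eqref{eq:osc}, $Z$ moves by more than $\eps'z$ in a given interval with $\PP_\mu$-probability at most $\e^{-(A+1)z^2}$. Apply \eqref{eq:path} at each endpoint, with $\eps'$ and $B=A+1$. Discard these exceptional events, which have $\PP_\nu$-mass $O(\e^{-z^2})$. Discard also the event $\sup_{s\le1}|\cM_s|>\eps'z$, which has mass $O(z^{-2})$ by Doob's inequality.

Suppose that a remaining path has $|Z_u|\le2z$ up to an endpoint $s$. Then $|Z_u-Z_0+\gamma\int_0^uZ|\le C\eps'z$ for all $u\le s$. Gr\"onwall's inequality gives $|Z_u-\e^{-\gamma u}Z_0|\le C\eps'z$ for $u\le s$, so $|Z_u|\le2z$ up to the next endpoint. By induction the path stays in $\Omega_z=\{|Z|\le2z\}$ and satisfies the first assertion.

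For the second assertion, let $\pi=g^2\mu$ be a distribution on $\Omega_z$. By \eqref{eq:twoscale} and the bound on $U'$,
\[
\sup_J\bar\pi\le\bar\pi(x_0n)+\int_J|\bar\pi'|\le C\sqrt{\cE(g)/n}+Cz/\ell.
\]
Thus $\int_J\bar\pi\log(\ell\bar\pi)\le C\sqrt{\cE(g)/\Delta}+Cz$. By \eqref{eq:static}, $-\int_J\bar\pi\log(\ell\bar\mu)\le Cz^2$. Now \eqref{eq:chain} shows that every $g$ supported on $\Omega_z$ satisfies
\[
\Ent_\mu g^2\le L\,\cE(g)+C_0z^2\mu(g^2),\qquad L=C+\frac1{z\Delta}=o(1/\Delta),
\]
where $C_0$ depends only on $d$.

Let $Q_t$ be the semigroup of the chain killed on leaving $\Omega_z$. By Gross's theorem (\cite{Gross}, \cite[Section~2.2]{Davies}), the last inequality implies $\|Q_tf\|_2\le\e^{C_0z^2}\|f\|_p$ whenever $1<p\le2$ and $(p-1)\e^{4t/L}\ge1$. Take $f=d\nu/d\mu$, $p=1+1/A$ and $t=1/\Delta$. Then $\|f\|_p\le\e^{z^2}$, so $\|Q_tf\|_2\le\e^{(C_0+1)z^2}$. The surviving paths that end where $Q_tf>\e^{(2C_0+3)z^2}$ therefore have mass at most $\e^{-z^2}$. Discard them, and set $A_0=2C_0+3$.
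\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:sharp}}

\begin{proof}[Proof of Items 1 and 3]
We show that the continuous-time chain mixes at time $t_*=\log N/(2\gamma\Delta)$. The claims then follow from \eqref{eq:sandwich} and \eqref{eq:transfer}, since $2nt_*$ is the stated number of steps. Fix $\eta>0$, a large constant $A$, and a sufficiently small $\eps>0$.

\emph{Upper bound.} Let $z_0=\sqrt N/\log N$. By \eqref{eq:burn} and \eqref{eq:decay}, $H(\nu_t|\mu)=o(z_0^2)$ at some time $t=O(\log\log N/\Delta)$. Hence the density of $\nu_t$ is at most $\e^{z_0^2}$ outside a set of $\nu_t$-mass $o(1)$. The entropy bound and \eqref{eq:static} also give $\nu_t(|Z|>z_0)=o(1)$; for $\delta>0$ we use in addition that $\nu_t(M<0)=o(1)$.

Discard these sets. Apply Lemma~\ref{lem:step} at the levels $z_i=(\e^{-\gamma}+\eps)^iz_0$ until $z_i<\log N$. This is possible because $A_0z_i^2\le Az_{i+1}^2$. It takes time at most $(1+\eta)t_*$ and loses mass $O(\sum_iz_i^{-2})=o(1)$. The remaining measure, once normalised, is at most twice the law of the chain and has relative entropy $O(\log^2N)$. By \eqref{eq:tv}, a further time $O(\log\log N/\Delta)=o(t_*)$ brings it within $o(1)$ of $\mu^+$ if $\delta>0$, and of $\mu$ if $\delta<0$.

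\emph{Lower bound.} Start from $\mu$ conditioned on $z_0/4<Z\le z_0/2$. By \eqref{eq:obs} and \eqref{eq:static}, its density is at most $\e^{AZ^2}$. We show that this pointwise bound can be maintained. Split the measure into bands $z/2<Z\le z$, with $z$ a power of two, and apply Lemma~\ref{lem:step} to each band. The retained paths have $Z_1/Z_0=\e^{-\gamma}\pm2\eps$. A state receives mass from at most three bands, each with $z\le4\e^\gamma Z_1$. So the new density is at most $3\exp(16\e^{2\gamma}A_0Z^2)\le\e^{AZ^2}$.

Repeat this $\lceil(1-\eta)\Delta t_*\rceil$ times. At every stage the retained paths have $Z\ge N^{\eta/4}$, so the total loss is $O(N^{-\eta/2}\log N)$. By monotonicity, $\nu_t(Z\ge N^{\eta/4})\to1$ uniformly for $t\le(1-\eta)t_*$. By \eqref{eq:static}, this increasing event has probability $o(1)$ under $\mu$, and also under $\mu^+$ when $\delta>0$.
\end{proof}

\begin{proof}[Proof of Item 2]
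Let $\zeta^n_s=n^{-3/4}M(I_{s\sqrt n})$. This is the process $Z$ up to convergent affine changes of space and time, and its drift in Lemma~\ref{lem:path} tends to $\kappa(aw\zeta-b\zeta^3)$.

Suppose first that the initial laws have bounded entropy relative to $\mu$. Then events of small $\PP_\mu$-probability are unlikely, so \eqref{eq:static} and \eqref{eq:osc} make $\zeta^n$ tight, with continuous limits. The martingale associated with $M_T$ has bounded jumps, and its quadratic variation grows at rate $\cL M_T^2-2M_T\cL M_T$. This rate is $C_T$-Lipschitz. By \eqref{eq:lip} and Lemma~\ref{lem:conc}(2), it is within $o(n)$ in $L^1(\mu)$ of its mean
\[
2\cE(M_T)=\frac{2n}{T^2}\int_0^T\!\!\int_0^T\kappa(u+u')\,du\,du'+o(n).
\]
By the martingale central limit theorem, the rescaled martingale tends to a Brownian motion independent of the initial value. Its variance parameter tends to $2\kappa$ as $T\to\infty$. Applying \eqref{eq:path} with $z$ large and then $\eps$ small, we conclude that every limit of $\zeta^n$ solves \eqref{eq:sde}.

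Now start from $V^+$. By \eqref{eq:burn}, the preceding argument applies from time $s_0\sqrt n$ for every $s_0>0$. So every limit solves \eqref{eq:sde} on $(0,\infty)$, and its marginals are dominated by those of the solution from $+\infty$. Conversely, the chain dominates the one started from $\mu(\cdot\mid M\ge Ln^{3/4})$, for every $L$. Hence $\zeta^n_s$ converges in law to the solution from $+\infty$.

By Theorem~\ref{thm:graph}, the density $\bar\mu$, rescaled by $n^{3/4}$, converges in $L^1$ to the stationary density of \eqref{eq:sde}. Lower semicontinuity gives $\liminf\|\nu_{s\sqrt n}-\mu\|_{\TV}\ge\Psi_w(s)$.

For the upper bound, let $0<s'<s$. By \eqref{eq:burn} and the entropy dissipation bound, some $t\in[s'\sqrt n,s\sqrt n]$ has $\cD=O(n^{-1/2})$ for $\nu=\nu_t$. Pass to a subsequence on which $t/\sqrt n$ converges. By \eqref{eq:twoscale} and Pinsker's inequality, $\|\nu-\mu\|_{\TV}\le\frac12\int_J|\bar\nu-\bar\mu|+o(1)$. Also by \eqref{eq:twoscale}, the rescaled densities $\bar\nu$ have uniformly bounded variation on compact sets, so their weak convergence holds in $L^1$. Therefore $\limsup\|\nu_{s\sqrt n}-\mu\|_{\TV}\le\Psi_w(s')$, and we let $s'\uparrow s$.

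Finally, $\|\nu_t-\mu\|_{\TV}$ is attained on an increasing event. So \eqref{eq:sandwich}, \eqref{eq:transfer} and the continuity of $\Psi_w$ transfer the limit to discrete time.
\end{proof}

\section{A Log-Sobolev Inequality for the Conditional Measures}\label{sec:lsi}

Given $S$, the set $I\setminus S$ does not depend on $Y$. It follows the hard-core model at activity $\lambda'=(1-\theta)\lambda$ on the graph obtained by deleting $S$ and its neighbours. Denote this conditional law of $I$ by $\mu^S$. For $|\delta|\le\theta/4$ we have
\begin{equation}\label{eq:sub}
(1-2\theta)\lambda_c\le\lambda'\le(1-\theta/2)\lambda_c.
\end{equation}
Chen, Liu and Vigoda~\cite{CLV21} proved that hard-core measures $\pi$ on graphs of maximum degree $d$ satisfy
\begin{equation}\label{eq:clv}
\Ent_\pi g^2\le C\pi(\Gamma(g)),
\end{equation}
uniformly for activities in a compact subset of $(0,\lambda_c)$. So the main task is to control the law of $S$.

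\subsection{The covariance matrix is almost of rank one}

\begin{lemma}\label{lem:cov}
There is $K=K(d)$ such that, for each $\eta>0$, the following holds for all small enough $\theta$ and large $n$. Consider the hard-core model on any induced subgraph $G'$ of $G$, at an activity satisfying \eqref{eq:sub}. Let $p=(p_v)$ be its vector of marginals and $\Cov$ its covariance matrix, extended by zero outside $G'$. Then the rows of $\Cov$ have $\ell^1$ norm at most $K/\theta$, and
\[
\theta\Cov\preceq\eta\,\mathrm{Id}+\frac Kn(\xi p)(\xi p)^{\mathsf T},\qquad\text{where }\xi p=(\xi_vp_v)_v.
\]
\end{lemma}

\begin{proof}
In this proof, constants do not depend on $\theta$, and $o(\cdot)$ refers to $\theta\to0$. Put $D=d-1$ and $\Sigma(u,v)=\xi_u\xi_v\Cov(u,v)$.

Fix $u\in G'$ and form the usual recursion tree. A node $x$ is a pair $(G_x,v)$, called a node with label $v$, and the root is $(G',u)$. If $v$ has neighbours $v_1,v_2,\dots$ in $G_x$, the children of $x$ are $x_i=(G_x-\{v,v_1,\dots,v_{i-1}\},v_i)$. Let $p_x$ be the marginal of $v$ in $G_x$. Then
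\[
\frac{p_x}{1-p_x}=\lambda'\prod_i(1-p_{x_i}).
\]
Give a non-root node $x$ the mass $m(x)=p_u(1-p_u)p_x^{-1/2}\prod_{x'}p_{x'}$, where $x'$ runs over the non-root nodes on the path to $x$, including $x$. Differentiating the recursion in the log-activity of $v$, and using that $G$ is bipartite, gives
\begin{equation}\label{eq:saw}
\Sigma(u,v)=p_u(1-p_u)\mathbf 1_{u=v}+\sum_{x\text{ labelled }v}\sqrt{p_x}\,m(x),\qquad m(x_i)=\sqrt{p_xp_{x_i}}\,m(x).
\end{equation}
Here and below, sums run over non-root nodes. Such a node has at most $D$ children, and we set $p_{x_i}=0$ for missing ones.

Let $\mathrm{loss}(x)=1-\sum_i\sqrt{p_xp_{x_i}}$, and let $q$ be the mean of the $D$ numbers $p_{x_i}$. By concavity,
\[
\Big(\sum_i\sqrt{p_xp_{x_i}}\Big)^2\le D^2q\,\frac{\lambda'(1-q)^D}{1+\lambda'(1-q)^D}.
\]
The right side is at most $1$ exactly when $\lambda'(D^2q-1)(1-q)^D\le1$. The function $(D^2q-1)(1-q)^D$ has the unique maximum $1/\lambda_c$, at $q=1/D$ (compare~\cite{CJ}). So \eqref{eq:sub} gives $\mathrm{loss}(x)\ge c\theta$. Moreover, for $\lambda'\le\lambda_c$, the loss vanishes only if $\lambda'=\lambda_c$ and all $p_{x_i}$ equal $1/D$; then $p_x=1/D$ too.

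Call $x$ \emph{regular} if $p_x$ and all $D$ numbers $p_{x_i}$ are within $\eps$ of $1/D$. By compactness, every other node has loss at least $c_\eps>0$. The sum $\sum_x\mathrm{loss}(x)m(x)$ telescopes to the mass of the first level, which is at most $d$. Hence the total mass is at most $C/\theta$, which gives the row bound. The irregular nodes have total mass at most $d/c_\eps$.

Let $g(v,v')$ be the mass of the nodes labelled $v'$ whose parent is labelled $v$, and let $g(v')=\sum_vg(v,v')$. Write $\approx$ for equality of vectors up to an $\ell^1$ error of $C\eps/\theta+C_\eps$. A regular node passes a fraction $1/D\pm\eps$ of its mass to each child, so on directed edges
\[
D\,g(v,v')\approx g(v)-g(v',v).
\]
Summing over $v'$ gives $\sum_{v'}g(v,v')\approx g(v)$. Summing over $v$ then gives $d\,g\approx\mathsf Ag$, where $\mathsf A$ is the adjacency matrix of $G$. By \eqref{eq:saw}, $\Sigma(u,\cdot)\approx g/\sqrt D$.

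Since $\eps$ is arbitrary, the rows of $\Sigma(d-\mathsf A)$ have $\ell^1$ norm $o(1/\theta)$. Its columns have $\ell^1$ norm $O(1/\theta)$, because $\Sigma$ is symmetric. Its operator norm is therefore $o(1/\theta)$. Let $\Pi$ be the projection onto constant vectors. The spectral gap of $G$ gives $\|\theta\Sigma(\mathrm{Id}-\Pi)\|=o(1)$, and so
\begin{equation}\label{eq:rankone}
\|\theta\Sigma-\alpha\Pi\|=o(1)\qquad\text{for some }\alpha\in[0,C].
\end{equation}

Choose $\eta'\ll\eta^2$, and take $R$ from (U) with accuracy $\eta'$. Suppose that at least $\eta'd^{-R-1}n$ vertices lie outside $G'$. Testing \eqref{eq:rankone} on their indicator gives $\alpha=o(1)$, and we are done. Otherwise, all but $O(\eta'n)$ vertices have an $R$-ball that is a tree contained in $G'$. Then $\|dp-\mathbf 1\|_2^2=O(\eta'n)$, so $\|\Pi-\frac{d^2}{2n}pp^{\mathsf T}\|=O(\sqrt{\eta'})$. Substituting this in \eqref{eq:rankone} proves the lemma.
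\end{proof}

\subsection{From a Bochner condition to an entropy bound}

Let $\rho$ be a positive distribution on the independent sets of $G$. If $v\notin S$ and $S+v$ is independent, put $r_v(S)=\rho(S+v)/\rho(S)$ and $\partial_vh(S)=h(S+v)-h(S)$. Otherwise set both to zero. Define the symmetric matrix $Q_S(u,v)=r_u(S)\,\partial_ur_v(S)$. Vector norms below are Euclidean.

\begin{lemma}\label{lem:bochner}
Suppose that, for every $S$, the nonzero $r_v(S)$ lie in $[1/L,L]$, $\|Q_S\|\le L$, and $Q_S\preceq\frac12\operatorname{diag}r(S)$. Then $\Var_\rho h\le2\rho\big(\sum_vr_v(\partial_vh)^2\big)$. Moreover, for any positive distribution $\rho'$ with ratios $r'$,
\[
H(\rho'|\rho)\le C_L\,\rho'\big(\|r'-r\|^2\big),\qquad
(\rho'(h)-\rho(h))^2\le C_L\max_S\|\partial h(S)\|^2\;\rho'\big(\|r'-r\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ generate the reversible chain that adds $v$ at rate $r_v$ and deletes each element at rate one. Expand $(\mathcal Kh)^2$, and use $\rho\big(\sum_{v\in S}\phi_v(S-v)\big)=\rho\big(\sum_vr_v\phi_v\big)$ to remove the deletions. This gives the Bochner identity
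\[
\rho\big((\mathcal Kh)^2\big)=\rho\Big(\sum_vr_v(\partial_vh)^2-\sum_{u,v}Q_S(u,v)\,\partial_uh\,\partial_vh+\sum_{u,v}r_u(S)r_v(S+u)(\partial_u\partial_vh)^2\Big).
\]
The right side is at least half the Dirichlet form, so the spectral gap is at least $1/2$.

For an independent set $W$ and $t\in[0,1)$, let $\rho_t^W(S)\propto\rho(S)(1-t)^{|S|}\mathbf 1\{S\supseteq W\}$. Its ratios are $(1-t)r_v$, so the same argument gives
\begin{equation}\label{eq:pinned}
\Var_{\rho_t^W}h\le2L(1-t)\max\|\partial h\|^2.
\end{equation}

Give the elements of $S\sim\rho$ independent uniform birth times in $[0,1]$, and let $S_t$ be the set born by time $t$. Given the past and $S_t=W$, the law of $S$ is $\rho_t^W$. So $(S_t)$ is a Markov process which adds $v\notin W$ at rate
\[
\Lambda_v(t,W)=\frac{\rho_t^W(v\in S)}{1-t}=\rho_t^W(r_v).
\]
If $W+v$ is independent, this rate is at least $L^{-1}(1+L)^{-d-1}$. Define $\rho'^{\,W}_t$ and $\Lambda'$ from $\rho'$ in the same way, and write $\E'$ for the expectation of that process. Put $e(t)=\E'\|(\Lambda'-\Lambda)(t,S_t)\|^2$. The relative entropy formula for jump processes gives
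\begin{equation}\label{eq:girsanov}
H(\rho'|\rho)\le\E'\int_0^1\sum_v\Big(\Lambda'_v\log\frac{\Lambda_v'}{\Lambda_v}-\Lambda_v'+\Lambda_v\Big)dt\le C_L\int_0^1e(t)\,dt.
\end{equation}

Let $h_t(W)=\rho_t^W(h)$. For addable $v$,
\[
\partial_vh_t(W)=\frac{\Cov_{\rho_t^W}(h,\mathbf 1\{v\in S\})}{(1-t)\Lambda_v(t,W)}.
\]
Applying \eqref{eq:pinned} to $h$ and to linear functions gives $\|\partial h_t\|\le C_L\max\|\partial h\|$. The process $h_t(S_t)$ is a martingale under $\rho$, so under $\rho'$ it has drift $\langle\Lambda'-\Lambda,\partial h_t\rangle$. Therefore
\begin{equation}\label{eq:transport}
\big(\rho'^{\,W}_t(h)-\rho_t^W(h)\big)^2\le C_L\max\|\partial h\|^2\;\E'\Big[\int_t^1\|\Lambda'-\Lambda\|^2ds\Bigm|S_t=W\Big].
\end{equation}

Use \eqref{eq:transport} with $h=\langle\psi,r\rangle$ for unit vectors $\psi$. Here $\partial_uh=(Q_S\psi)_u/r_u$, so $\|\partial h\|\le L^2$. Since
\[
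\Lambda'-\Lambda=\rho'^{\,W}_t(r'-r)+(\rho'^{\,W}_t-\rho_t^W)(r),
\]
we obtain $e(t)\le2\rho'(\|r'-r\|^2)+C_L\int_t^1e(s)\,ds$. By Gr\"onwall's inequality, $e(t)\le C_L\rho'(\|r'-r\|^2)$. Now \eqref{eq:girsanov}, and \eqref{eq:transport} at $t=0$, give the two claims.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsi}}

Take $K$ from Lemma~\ref{lem:cov}. We check the hypotheses of Lemma~\ref{lem:bochner} for $\rho_y$. Let $\theta'=\theta/(1-\theta)$, and let $p$ and $\Cov$ refer to $I\setminus S$ under $\mu^S$. Then
\[
r_v(S)=\theta'p_ve_v,\qquad e_v=\omega_y(S+v)/\omega_y(S).
\]
The nonzero $p_v$ are bounded below in terms of $d$ alone, and $|\log e_v|\le CK/\theta$. The second term in $\omega_y$ provides an upper bound that does not depend on $\theta$:
\[
\log e_v\le\frac{K}{\theta n}\big(|S|+\theta|y|-(|S|-2\theta n)_+\big)\le3K.
\]

Let $p_{uv}=\mu^S(u,v\in I\setminus S)$ for $u\ne v$, and $p_{uu}=0$. Let $c_S\in[0,1]$ be the second forward difference of $\frac12(\,\cdot-2\theta n)_+^2$ at $|S|$. Then
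\[
\frac{Q_S(u,v)}{\theta'^2e_ue_v}=p_{uv}\exp\Big(-\frac{K}{\theta n}(\xi_u\xi_v+c_S)\Big)-p_up_v.
\]
By the row bound in Lemma~\ref{lem:cov}, this matrix is within $O_\theta(1/n)$ in norm of
\[
\Cov-\operatorname{diag}p-\frac K{\theta n}\big((\xi p)(\xi p)^{\mathsf T}+c_S\,pp^{\mathsf T}\big)\preceq\frac\eta\theta\,\mathrm{Id}.
\]
So $\|Q_S\|=O_\theta(1)$ and $Q_S\preceq3\eta\theta'\operatorname{diag}(e_v^2)$. Choose $\eta$ so that $3\eta\e^{3K}\le p_v/2$ whenever $p_v>0$, and then fix $\theta$ by Lemma~\ref{lem:cov}. As $Q_S$ vanishes on the coordinates with $p_v=0$, we get $Q_S\preceq\frac12\operatorname{diag}r$. Lemma~\ref{lem:bochner} applies, and gives $\Var_{\rho_y}M(S)\le Cn$.

By continuity we may assume that $\nu_y=f\mu_y$ with $f>0$. Extend $\nu_y$ to pairs $(I,S)$, using the same conditional law of $S$ given $I$ as for $\mu_y$. Let $\rho'$ be the law of $S$, and $\nu^S$ the law of $I$ given $S$. For addable $v$ we have $r_v'(S)=\theta'e_v\nu^S(\sigma_v)$. By \eqref{eq:clv} and Lemma~\ref{lem:conc}(1), $\|r'-r\|^2\le CH(\nu^S|\mu^S)$. The chain rule, Lemma~\ref{lem:bochner} and \eqref{eq:clv} give
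\[
H(\nu_y|\mu_y)=H(\rho'|\rho_y)+\rho'\big(H(\nu^S|\mu^S)\big)\le C\rho'\big(H(\nu^S|\mu^S)\big)=C\rho_y(\Ent_{\mu^S}f)\le C\mu_y\big(\Gamma(\sqrt f)\big).
\]
Finally, $\partial_y\log(\bar\nu/\bar\mu)=\frac Kn(\rho'(M)-\rho_y(M))$. By Lemma~\ref{lem:bochner}, its square is at most $\frac Cn\rho'(H(\nu^S|\mu^S))\le\frac CnH(\nu_y|\mu_y)$.\qed

\subsection{From conditional measures to a global sampler}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}, Item 2]
For $y\in J$, consider single-site heat-bath dynamics for the law of $(I,S)$ given $Y=y$. Each vertex has three states, and a step takes $O(1)$ arithmetic operations. We claim that the spectral gap is at least $c/n$. For a function $f(I,S)$, put $g(S)=\mu^S(f(\cdot,S))$. Then
\[
\partial_vg(S)=\mu^S\big(f(\cdot,S+v)-f(\cdot,S)\bigm|v\in I\big)+\Cov_{\mu^S}(f,\sigma_v)/p_v,
\]
and $\sum_v\Cov_{\mu^S}(f,\sigma_v)^2\le C\Var_{\mu^S}f$ by Lemma~\ref{lem:cov}. Insert this into the Poincar\'e inequality for $\rho_y$. Since $\Var f=\Var_{\rho_y}g+\rho_y(\Var_{\mu^S}f)$, the claim follows from \eqref{eq:clv}. In particular, $O(n^2)$ steps produce an $\e^{-n}$-sample from $\mu_y$.

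It remains to sample $y$ from $\bar\mu$ on $J$. Up to a known factor, $\bar\mu(y)$ is the partition function of an exponential family in $y$. Its Hamiltonian $KM(S)/n$ is bounded and takes $O(n)$ values. For such a family with gap $c/n$, and for inverse-polynomial $\eta$, the annealing procedure of \cite[Lemmas~15 and~16]{GS} uses $O(n\log n)$ stages of $O(n\log n)$ steps. Up to a total variation error $\eta$, it returns a number $\hat R\ge0$ with
\[
\E\hat R=R:=\bar\mu(y)/\bar\mu(0),\qquad\E\big[\hat R\,\mathbf 1\{\hat R>4R\}\big]\le\eta R.
\]

Propose $y\in J$ with density proportional to $\e^{-nF(y/n)}$. Here $F$ is an explicit nondegenerate extremum in four variables (Section~\ref{sec:graph}), so Newton's method evaluates it to the required precision. Accept $y$ with probability
\[
\min\Big\{1,\ \frac{\hat R\,\e^{n(F(y/n)-F(0))}}{4\log n}\Big\}.
\]
By Theorem~\ref{thm:graph}, $R\,\e^{n(F(y/n)-F(0))}\in[1/\log n,\log n]$. So the truncation affects at most an $\eta$-fraction of the mean, and $O(\log^3n)$ trials suffice. The accepted $y$ is within $\eta(\log n)^{O(1)}$ of the required law. Output a sample from $\mu_y$, and note that $\int_J\bar\mu(y)\mu_y\,dy$ is exponentially close to $\mu$.
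\end{proof}

\section{Partition Function Estimates}\label{sec:graph}

Here we prove Theorem~\ref{thm:graph}. By contiguity~\cite{MRRW}, we may take $G$ to be a union of $d$ independent uniform perfect matchings. Let $\mathcal Z_{k,l}$ count the independent sets with $k$ vertices in $V^+$ and $l$ in $V^-$. Put $h(\alpha)=\alpha\log\alpha-(d-1)(1-\alpha)\log(1-\alpha)$ and
\[
\Phi(\alpha,\beta)=(\alpha+\beta)\log\lambda-h(\alpha)-h(\beta)-d(1-\alpha-\beta)\log(1-\alpha-\beta).
\]
We use the following results of Mossel, Weitz and Wormald \cite[Proposition~3.1, Lemma~3.2, and Theorems~3.3 and~3.4 with their proofs]{MWW}. Let $\mathcal U$ be a small closed neighbourhood of $(1/d,1/d)$.
\begin{itemize}
\item[(M1)] We have $\lambda^{k+l}\E\mathcal Z_{k,l}=n^{O(1)}\e^{n\Phi(k/n,l/n)}$. At $\lambda_c$, the unique maximiser of $\Phi$ is $(1/d,1/d)$.
\item[(M2)] The second moment of $\mathcal Z_{k,l}$ is a sum of ratios of factorials, indexed by the overlaps of two independent sets. At densities $(1/d,1/d)$, its exponent has a unique maximum. This maximum is nondegenerate and occurs at the overlaps of two uncorrelated sets.
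\item[(M3)] If $(k,l)/n$ converges in $\mathcal U$, then $W_{k,l}=\mathcal Z_{k,l}/\E\mathcal Z_{k,l}$ satisfies the hypotheses of small subgraph conditioning. The cycle counts have limiting means $m_i$, which become $m_i(1+\eps_i)$ under weighting by $W_{k,l}$, where $\eps_i\ge0$. Also $\E W_{k,l}^2\to\exp(\sum_im_i\eps_i^2)\le C$.
\end{itemize}
In~\cite{MWW} the densities in (M3) are fixed and rational. The Laplace and cycle computations depend on them only through their limits, and apply to convergent sequences.

By \cite[Theorem~1]{Janson}, $W_{k,l}$ converges in law to $\prod_i(1+\eps_i)^{\mathrm{Poi}(m_i)}\e^{-m_i\eps_i}$, with independent Poisson variables. The moment of order $-3$ of this limit is at most $\exp(6\sum_im_i\eps_i^2)$. Passing to subsequences, we obtain
\begin{equation}\label{eq:lowertail}
\limsup_{n\to\infty}\max_{(k,l)\in n\mathcal U}\Pr(W_{k,l}\le\eps)\le C\eps^3\qquad(\eps>0).
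\end{equation}

\subsection{The first moment}

Up to a factor independent of $x$, the density $\bar\mu(nx)$ equals
\begin{equation}\label{eq:sum}
\sum_{k,l}\lambda^{k+l}\mathcal Z_{k,l}\;\E[\omega_{nx}(S)\mid k,l].
\end{equation}
Its expectation is a sum over $(\alpha,\beta)=(k,l)/n$ and $s^\pm=|S\cap V^\pm|/n$. With $\mathrm{kl}$ denoting binary relative entropy, the exponent is
\[
\Phi(\alpha,\beta)-\alpha\,\mathrm{kl}\Big(\frac{s^+}\alpha,\theta\Big)-\beta\,\mathrm{kl}\Big(\frac{s^-}\beta,\theta\Big)-\frac K{2\theta}\big[(s^+-s^--\theta x)^2+(s^++s^--2\theta)_+^2\big].
\]
Define $-F(\delta,x)$ to be its maximum.

Write $\alpha,\beta=1/d+u\pm m/2$. At $1/d$ we have $h''=0$, $h'''=-d^3/(d-1)$ and $h''''=2d^4(d-2)/(d-1)^2$. For $m=O(\eps)$ and $u,\delta=O(\eps^2)$, up to a function of $\delta$,
\begin{equation}\label{eq:landau}
-\Phi=\frac{2d^2}{d-2}u^2-2\delta u-\frac{d^3}{4(d-1)}um^2+\frac{d^4(d-2)}{96(d-1)^2}m^4+O(\eps^6).
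\end{equation}
At $\delta=x=0$, by (M1), the full exponent has the unique maximiser $u=m=0$, $s^\pm=\theta/d$. It is nondegenerate: $\Phi$ controls $u$, the entropy terms control $s^+-\theta\alpha$ and $s^--\theta\beta$, and the last term controls $s^+-s^-$.

For small $(\delta,x)$ the maximiser therefore remains unique and nondegenerate, and depends smoothly on the parameters. So $F$ is smooth, and it is even in $x$ by symmetry. If $x=O(\eps)$ and $\delta=O(\eps^2)$, the stationarity equations give $u=O(\eps^2)$ and $m=x+O(\eps^3)$. The terms other than $\Phi$ then contribute $O(\eps^6)$. Minimising \eqref{eq:landau} over $u$ yields
\[
F(\delta,x)-F(\delta,0)=-\frac{d(d-2)}{8(d-1)}\delta x^2+\frac{d^4(d-2)}{(d-1)^2}\Big(\frac1{96}-\frac1{128}\Big)x^4+O(\eps^6).
\]
The main terms are $-a\delta x^2/2+bx^4/4$. As $F$ is smooth and even, the stated expansions of $F'$ and $F''$ follow.

\subsection{Smoothness of the fluctuations}

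Let $\Xi(\delta,x)$ be the part of \eqref{eq:sum} with $(k,l)\in n\mathcal U$, and let $W=\Xi/\E\Xi$. We show that $\log W$ is bounded in probability in $C^2$ on a small rectangle of parameters around $(0,0)$. A related combination of tightness and small subgraph conditioning appears in~\cite{CWZ}.

We use Laplace's method with parameters. Consider a lattice sum whose exponent depends smoothly on parameters and has a unique nondegenerate interior maximum. Stirling's formula gives an amplitude near the maximum that, after removing a power of $n$, is bounded below and has bounded derivatives of every order. A smooth cutoff around the maximum, followed by Poisson summation, replaces the sum by an integral. The relative error is superpolynomially small, also after differentiating in the parameters. By the Morse lemma with parameters, the sum is thus a power of $n$, times the exponential of $n$ times the maximum, times a function that is bounded below and bounded in every $C^j$, uniformly in $n$.

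Applied to $\E\Xi$, this shows that $\log\E\Xi+nF$ has bounded derivatives. The method also applies to $\E[\Xi(\delta,x)\Xi(\delta',x')]$. Indeed, for any two pairs of densities, the uncorrelated overlaps are a stationary point, at which the exponent is the sum of the two first moment exponents. By (M2) and continuity, this point is the unique maximum and is nondegenerate when both pairs lie in $\mathcal U$. So the exponential factors cancel in $\E[W(\delta,x)W(\delta',x')]$. The powers of $n$ cancel too, because $1\le\E W^2\le C$ by (M3).

Hence $\E[W(\delta,x)W(\delta',x')]$ is bounded in every $C^j$. Differentiating in both arguments shows that each partial derivative of $W$ has bounded second moment. By the Sobolev embedding $H^4\subset C^2$ in two dimensions, $\|W\|_{C^2}$ is bounded in probability.

It remains to bound $W$ from below. Each $W(\delta,x)$ is an average of the $W_{k,l}$ with deterministic weights. Markov's inequality gives $\Pr(W(\delta,x)\le2\eps)\le2\max_{k,l}\Pr(W_{k,l}\le4\eps)$. If $\|W\|_{C^2}\le L$ and $\min W\le\eps$, then $W\le2\eps$ somewhere on a fixed net of $CL^2/\eps^2$ points. By \eqref{eq:lowertail}, this has probability at most $CL^2\eps+o(1)$. So $1/\min W$ is bounded in probability, and therefore so is $\|\log W\|_{C^2}$.

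Finally, consider the part of \eqref{eq:sum} outside $n\mathcal U$. At $\delta=x=0$ it is whp at most $\e^{-cn}\E\Xi$, by (M1) and Markov's inequality. Moving the parameters changes each term by a factor $\e^{O((\delta_0+x_0)n)}$. If $\delta_0$ and $x_0$ are small, this part and its first two derivatives are therefore exponentially smaller than $\Xi$ on the whole rectangle. It follows that the first two derivatives of $U(nx)-nF(x)$ are bounded in probability, uniformly in $(\delta,x)$. This proves Theorem~\ref{thm:graph}.\qed

\appendix
\section{Remaining Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We follow~\cite{BG}. Let $h$ be $1$-Lipschitz and $s\in[0,1]$. The hypothesis and the variational formula for entropy give
\[
\Ent_\pi\e^{sh}\le Cs^2\pi\big(\e^{sh}\Gamma(h)\big)\le\frac{s^2}2\Big(\Ent_\pi\e^{sh}+\pi(\e^{sh})\log\pi\big(\e^{2C\Gamma(h)}\big)\Big).
\]
Rearranging and applying Herbst's argument,
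\begin{equation}\label{eq:herbst}
\log\pi\big(\e^{h-\pi(h)}\big)\le\log\pi\big(\e^{2C\Gamma(h)}\big).
\end{equation}
Item~2 follows for $L\le1$. For $L>1$ it is trivial, since $h$ has oscillation at most $2nL$.

For the other items we use $\nu(h)-\pi(h)\le H+\log\pi(\e^{h-\pi(h)})$. Let $\psi_v=\nu(\sigma_v)-\pi(\sigma_v)$ and $h=s\sum_v\psi_v\sigma_v$. Then $s\|\psi\|^2\le H+2Cs^2\|\psi\|^2$, and a small constant $s$ gives Item~1. For Item~3, \eqref{eq:herbst} and Item~2 give
\[
\log\pi\big(\e^{s(h-\pi(h))}\big)\le Cs^2\eta^2n+Cs^4L^2n\le Cs^2\eta^2n\qquad(|s|\le\eta/L).
\]
Choose $|s|=\min\{\eta/L,\sqrt{H/n}/\eta\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Run the chains from $I$ and $I-u$ with the same updates. A disagreement reaches distance $r$ by time $T$ only if the clocks along some path of length $r$ from $u$ ring in order. This has probability at most $\phi(r)=(dT)^r/r!$. For $s\le T$ and every vertex $x$, it follows that
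\[
|\nabla_uP_s\sigma_x|\le\phi(\operatorname{dist}(u,x)),\qquad
|\nabla_u\nabla_vP_s\sigma_x|\le2\sqrt{\phi(\operatorname{dist}(u,x))\,\phi(\operatorname{dist}(v,x))}.
\]
So each $h\in\mathcal S_T$ has $|\nabla_uh|\le C_T$ and $\sum_{v\ne u}\max|\nabla_u\nabla_vh|\le C_T$. This gives Item~1.

For Item~2, consider a vertex whose $R$-ball is a tree. By monotonicity, its spin lies between those of the two chains on the ball with extreme initial and boundary conditions. By (U), for large $R$ and then large $T_0$, it is occupied at time $T_0$ with probability $1/d\pm x/8$. Hence $|P_{T_0}M|\le xn/2$. The martingale $(P_{T_0-s}M)(I_s)$ has bounded jumps, at rate at most $2n$, so Freedman's inequality proves the claim at time $T_0$. The Markov property extends it to later times.

For Item~3, write $\cE(M,P_sM)=(1+\lambda)^{-1}\sum_v\mu(\sigma_v\,\xi_v\nabla_vP_sM)$. By monotonicity, $\xi_v\nabla_vP_sM(I)$ is the expected number of disagreements at time $s$ between the chains from $I$ and $I-v$. By the first paragraph, it is uniformly approximated by a function of a bounded neighbourhood of $v$. Uniqueness at $\lambda_c$ implies that $\mu$ converges locally to the Gibbs measure on the tree. Each of the $2n$ terms is bounded, and all but $o(n)$ of them tend to $\mathsf d(s)/d$.
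\end{proof}

\end{document}
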